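\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\epsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}

\title{Polynomial growth of Hecke fields over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, as $N$ runs through the powers of a fixed prime, almost all newforms of a given weight $k\geq 2$ on $\Gamma_1(N)$ have Hecke fields of degree at least a positive power of $N$ over the maximal abelian extension of $\Q$. As an application, we show that for every $\e>0$ there are infinitely many $N$ such that $J_0(N)$ has a $\Q$-simple factor of dimension at least $N^{2/3-\e}$.
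\end{abstract}

\maketitle

\section{Introduction}

Let $k\geq 2$ be an integer. For a Dirichlet character $\chi$ modulo $N$, let $\cF_k(N,\chi)$ be the set of normalized newforms $f=\sum_{b\geq 1}a_b(f)q^b$ of weight $k$, exact level $N$ and nebentypus $\chi$. The coefficients of $f$ generate a number field $\Q(f)$, the Hecke field of $f$. When $N$ is divisible by a high power of a prime, this field is large for a local reason: it contains an abelian field determined by the local component of $f$ at that prime. The part of $\Q(f)$ which is not abelian is measured by
$$
d(f)=[\Qab(f):\Qab]=[\Q(f):\Q(f)\cap\Qab].
$$
Maeda's conjecture and its generalizations (\cite{HM}, \cite{Tsaknias}) suggest that Galois orbits of newforms are about as large as the local invariants allow, so that $d(f)$ should usually exceed a power of $N$. To our knowledge, such a bound has not been proved for any infinite sequence of newforms of fixed weight. We establish it for almost all newforms on $\Gamma_1(N)$ when the level grows at a fixed prime.

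\subsection{}
Fix a prime $p$ and a positive integer $M$ prime to $p$. For $n\in\N$, let $\cX_n$ be the set of characters $\chi$ modulo $Mp^n$ such that $\chi(-1)=(-1)^k$ and $p^n$ divides the conductor of $\chi$. For large $n$ and $\chi\in\cX_n$, the space $S_k(Mp^n,\chi)$ has dimension $\asymp p^n$.

The problem of how the Hecke fields in this tower grow over cyclotomic fields goes back to Hida (\cite{Hida11}, \cite{Hida14}). He showed that their degrees over $\Q(\mu_{p^\infty})$ are unbounded along any ordinary family without complex multiplication. His theorem gives no rate, and the ordinary forms make up only a bounded number of members of $\cF_k(Mp^n,\chi)$. We consider the forms of all slopes, and estimate the number
$$
E(n,\chi;D)=\#\{f\in\cF_k(Mp^n,\chi)\mid d(f)\leq D\}.
$$

\begin{thm}\label{MAIN1}
Suppose $p$ is odd. There exists a constant $A>1$, depending only on $p$ and $M$, such that for any $\e>0$,
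\begin{align}
E(n,\chi;D)\ll_{\e,p,M,k} D^{A}\,p^{\e n},\qquad n\in\N,\ \chi\in\cX_n,\ D\geq 1.
\label{mainbound}
\end{align}
\end{thm}

In two cases we have a small explicit exponent. Set
$$
\kappa_p=\frac{\log (p!)}{p\log p}.
$$
Then $\kappa_2=1/2$, and $\kappa_p\to 1$ as $p\to\infty$.

\begin{thm}\label{MAIN2}
Suppose either $p=2$ and $M=1$, or $p\geq 43$ and $M=2$. Then \eqref{mainbound} holds with $A=1+2/\kappa_p$. In particular, it holds with $A=5$ for the levels $2^n$.
\end{thm}

The condition on the nebentypus disappears if all characters are taken together.

\begin{cor}\label{COR}
Let $p$, $M$ and $A$ be as in Theorem~\ref{MAIN1} or Theorem~\ref{MAIN2}, and let $0<\delta<1/A$. There exists $\eta>0$ such that, among the newforms $f$ of weight $k$ on $\Gamma_1(Mp^n)$, those with $d(f)\leq p^{\delta n}$ have proportion $O(p^{-\eta n})$ as $n\to\infty$.
\end{cor}

For example, almost all newforms of weight $k$ on $\Gamma_1(N)$, $N=2^n$, satisfy $d(f)>N^{1/5-\e}$.

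\subsection{}
Let $\Delta(N)$ denote the largest dimension of a $\Q$-simple factor of the Jacobian $J_0(N)$. It is the maximum of $[\Q(f):\Q]$ over the newforms of weight $2$, trivial nebentypus and level dividing $N$. Serre \cite{Serre} proved that $\Delta(N)\to\infty$. For $N$ prime to a fixed prime, Royer \cite{Royer} and Murty and Sinha \cite{MS} obtained $\Delta(N)\gg\sqrt{\log\log N}$, and Bettin, Perret-Gentil and Radziwi\l\l\ \cite{BPR} improved this to $\log\log N$ (see also \cite{LS}). Billerey and Menares \cite{BM} obtained $\Delta(N)\gg\log N$ on a set of primes of positive density. Much larger factors occur at highly ramified levels, owing to the following result.

\begin{thm}[Brumer {\cite[Theorem 5.5]{Brumer}}]
Let $f$ be a newform of weight $2$ and trivial nebentypus whose level is divisible by $p^m$. If $s=\lceil \frac m2-1-\frac1{p-1}\rceil$ is positive, then $\Q(f)$ contains the maximal real subfield of $\Q(\mu_{p^s})$.
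\end{thm}

This gives $\Delta(N)\gg_p N^{1/2}$ for large powers $N$ of $p$. The genus of $X_0(N)$ is $N^{1+o(1)}$, but as far as we know the exponent $1/2$ has not been exceeded along any sequence of levels. Theorems~\ref{MAIN1} and \ref{MAIN2} allow us to exceed it.

\begin{thm}\label{MAIN3}
Let $\e>0$.
\begin{itemize}
\item[(1)] For every prime $p$ there exists $\delta_p>0$ such that $\Delta(N)\geq N^{1/2+\delta_p}$ for all sufficiently large powers $N$ of $p$.
\item[(2)] We have $\Delta(N)\geq N^{3/5-\e}$ for all sufficiently large powers $N$ of $2$.
\item[(3)] If $p$ is a prime sufficiently large in terms of $\e$, then $\Delta(N)\geq N^{2/3-\e}$ for $N=2p^m$ and all sufficiently large $m$.
\end{itemize}
\end{thm}

These exponents are still smaller than the exponent $1-\e$ suggested by the Maeda-type conjectures (cf.\ \cite[Conjecture 1]{BPR}). Moreover, \eqref{mainbound} is a counting statement and gives no lower bound for a prescribed form.

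\subsection{}
Like the arguments of Serre and Royer, our proof compares two facts: the Hecke eigenvalues at a fixed prime are well spread, and algebraic integers of small degree with bounded conjugates are scarce. Over $\Qab$ the finiteness statement they use is false, as sums of two roots of unity show. We therefore count $p$-adic valuations of eigenvalues in place of the eigenvalues themselves.

In \S 2 we show that the valuation of a cyclotomic integer with small conjugates has few non-zero digits in base $p$. This combines a mean square identity of Cassels \cite{Cassels} with an inequality from coding theory due to Massey, Costello and Justesen \cite{MCJ}. (Short sums of roots of unity are used for a different purpose, in connection with Hida's theorem, in \cite{Stubley}.) In \S 3 we apply the result to symmetric functions of the $U_p$-eigenvalues in a Galois orbit. It follows that the least slope in a small orbit lies in a thin set. Since each slope occurs a bounded number of times, there are few small orbits, and all the theorems follow. The bounds for the multiplicities of slopes are postponed to \S 4. They rest on the descriptions of the boundary of the eigencurve by Diao and Yao \cite{DY} for Theorem~\ref{MAIN1}, and by Buzzard and Kilford \cite{BK} and Liu, Wan and Xiao \cite{LWX} for Theorem~\ref{MAIN2}. The size of the thin set is estimated in \S 5, which is independent of the other sections.

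\medskip
\noindent
{\bf Notation} :
\begin{itemize}
\item $\N=\{1,2,\dots\}$. For $x\in\R$, we write $\{x\}=x-\lfloor x\rfloor$.
\item We fix embeddings $\bar\Q\subset\C$ and $\bar\Q\subset\bar\Q_p$.
\begin{itemize}
\item $\Qab$ : the union of all cyclotomic fields.
\item $v$ : the valuation of $\bar\Q_p$ with $v(p)=1$.
\item $\fm$ : the maximal ideal of the valuation ring $\bar\Z_p$, with residue field $\bar\F_p$.
\item $H(t)$ : the largest complex absolute value of a conjugate of $t\in\bar\Q$.
\end{itemize}
\item For $y\in\Z[1/p]$ with $\{y\}=\sum_{i\geq 0}y_i\,p^{-i-1}$, a finite sum with $0\leq y_i<p$, we set
$$W(y)=\prod_{i\geq 0}(1+y_i).$$
\item For $\chi\in\cX_n$, we abbreviate $\cF_k(Mp^n,\chi)$ to $\cF(n,\chi)$. For $f$ in this set,
\begin{itemize}
\item $s(f)=v(a_p(f))$ : the slope of $f$.
\item $\theta_f$ : the reduction of $f$, i.e., the function $b\mapsto a_b(f)\bmod\fm$ on the positive integers prime to $Mp$.
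\end{itemize}
\item Implied constants may depend on $p$, $M$, $k$ and $\e$, but not on $n$, $\chi$ or $D$.
\end{itemize}

\section{Valuations of cyclotomic integers}

The following lemma is contained in \cite{MCJ}. We include a proof.

\begin{lem}\label{weight}
Let $P\in\bar\F_p[X]$ be a non-zero polynomial whose order of vanishing at $X=1$ is exactly $j=\sum_{h\geq 0} j_hp^h$, where $0\leq j_h<p$. Then $P$ has at least $\prod_h(1+j_h)$ non-zero coefficients.
\end{lem}
\begin{proof}
Write $P=\sum_{e\in S}c_eX^e$ with all $c_e\neq0$. The coefficient of $(X-1)^i$ in $P$ is $u_i=\sum_{e\in S}c_e\binom ei$. Thus $u_i=0$ for $i<j$ and $u_j\neq0$. Let $I$ be the set of integers $0\leq i\leq j$ such that $p\nmid\binom ji$. By Lucas' theorem, $\#I=\prod_h(1+j_h)$. Consider the square matrix with entries
$$
B_{i,i'}=\sum_{e\in S}c_e\binom ei\binom e{j-i'},\qquad i,i'\in I.
$$
It is a sum of $\#S$ matrices of rank at most one. On the other hand, the polynomial $\binom xa\binom xb-\binom{a+b}a\binom x{a+b}$ is integer valued of degree less than $a+b$, so it is a $\Z$-linear combination of the $\binom xc$ with $c<a+b$. Hence $B_{i,i'}=0$ for $i<i'$, and $B_{i,i}=\binom jiu_j\neq0$. The matrix is therefore invertible, and $\#I\leq\#S$.
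\end{proof}

\begin{prop}\label{cyclo}
Let $t$ be a non-zero algebraic integer in $\Qab$. Then $(p-1)v(t)\in\Z[1/p]$ and
$$
W\bigl((p-1)v(t)\bigr)\leq H(t)^2.
$$
\end{prop}
\begin{proof}
Choose $a\geq0$ and $m$ prime to $p$ such that $t\in K=\Q(\mu_{mp^{a+1}})$. Let $K_0=\Q(\mu_{mp})$, and let $\zeta$ be a root of unity of order $p^{a+1}$. Then $[K:K_0]=p^a$, and we can write
$$
t=\sum_{0\leq e<p^a}c_e\zeta^e
$$
with algebraic integers $c_e\in K_0$. The extensions $\sigma$ to $K$ of an embedding $\tau:K_0\to\C$ send $\zeta$ to the various $p^a$-th roots of $\tau(\zeta^{p^a})$. By orthogonality, the mean of $|\sigma(t)|^2$ over these extensions is $\sum_e|\tau(c_e)|^2$. If $c_e\neq0$, then its norm is a non-zero integer, and the mean of $|\tau(c_e)|^2$ over all $\tau$ is at least $1$ by the arithmetic-geometric mean inequality. Consequently
\begin{align}
\#\{e\mid c_e\neq0\}\leq H(t)^2.
\label{sparse}
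\end{align}

We have $v(K_0^\times)=(p-1)^{-1}\Z$. Let $c$ be one of the $c_e$ with the least valuation, and set
$$
P(X)=c^{-1}\sum_{0\leq e<p^a}c_eX^e=\sum_{0\leq i<p^a}u_i(X-1)^i.
$$
The coefficients $u_i$ lie in $K_0\cap\bar\Z_p$, and at least one of them is a unit of $\bar\Z_p$. Let $j$ be the least index with $v(u_j)=0$; it is the order of vanishing of $P\bmod\fm$ at $1$. Since $(p-1)v(\zeta-1)=p^{-a}$, the number $(p-1)v(u_i(\zeta-1)^i)$ equals $jp^{-a}<1$ for $i=j$, is at least $1$ for $i<j$, and exceeds $jp^{-a}$ for $i>j$. From $t=cP(\zeta)$, we obtain
$$
(p-1)v(t)\in jp^{-a}+\Z.
$$
Thus $W((p-1)v(t))$ is the product appearing in Lemma~\ref{weight}. That lemma, applied to $P\bmod\fm$, and \eqref{sparse} give the assertion.
\end{proof}

\section{Counting of small Galois orbits}

Let $\chi\in\cX_n$ and $f\in\cF(n,\chi)$. Since the level of $f$ and the conductor of $\chi$ have the same $p$-part, we have $|a_p(f)|^2=p^{k-1}$ (\cite[Theorem 4.6.17]{Miyake}). The same holds for every conjugate of $f$. As $a_p(f)$ is an algebraic integer, it follows that
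\begin{align}
H(a_p(f))=p^{(k-1)/2},\qquad 0\leq s(f)\leq k-1.
\label{weil}
\end{align}
The group $\Gal(\bar\Q/\Q(\chi))$ permutes $\cF(n,\chi)$, and $d(f)$ is the cardinality of the orbit of $f$ under its subgroup $\Gal(\bar\Q/\Qab)$.

We consider the following two conditions, in which $n$ ranges over all sufficiently large integers and $\chi$ over $\cX_n$.
\begin{itemize}
\item[(a)] There exists $R\in\N$, independent of $n$ and $\chi$, such that at most $R$ members of $\cF(n,\chi)$ have any given slope.
\item[(b)] The reductions $\theta_f$ for $f\in\cF(n,\chi)$ lie in a finite set $\Theta$ independent of $n$ and $\chi$, and fewer than $p$ members of $\cF(n,\chi)$ have any given pair of slope and reduction.
\end{itemize}
Note that (b) implies (a) with $R=p\,\#\Theta$. The next proposition is proved in \S 4.

\begin{prop}\label{slopes}
\begin{itemize}
\item[(1)] If $p$ is odd, then {\rm (a)} holds with $R$ depending only on $p$ and $M$.
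\item[(2)] If $p=2$ and $M=1$, then {\rm (a)} holds with $R=1$.
\item[(3)] If $p\geq43$ and $M=2$, then {\rm (b)} holds.
\end{itemize}
\end{prop}

\begin{lem}\label{L}
Assume {\rm (a)}. There exists $L\in\N$ such that, for all large $n$, all $\chi\in\cX_n$ and all $f,g\in\cF(n,\chi)$ with $s(f)=s(g)$,
$$
L\,s(f)\in p^{-n}\Z,\qquad \bigl(a_p(g)/a_p(f)\bigr)^L\equiv1\pmod{\fm}.
$$
\end{lem}
\begin{proof}
The values of $\chi$ lie in $F_n=\Q_p(\mu_{\varphi(Mp^n)})$. The cardinality $q_0$ of the residue field of $F_n$ is independent of $n$, and the ramification index of $F_n/\Q_p$ divides $(p-1)\varphi(M)p^n$. The group $\Gal(\bar\Q_p/F_n)$ preserves $v$, so it permutes the at most $R$ members of $\cF(n,\chi)$ of slope $s(f)$. Hence the coefficients of all these members lie in one extension of $F_n$ whose degree divides $R!$. We may take $L=R!\,(p-1)\varphi(M)(q_0^{R!}-1)$.
\end{proof}

\begin{prop}\label{count}
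Under {\rm (a)}, the estimate \eqref{mainbound} holds with $A=1+2R/\kappa_p$. Under {\rm (b)}, it holds with $A=1+2/\kappa_p$.
\end{prop}
\begin{proof}
We may assume that $n$ is large. Let $L$ be as in Lemma~\ref{L}, and let $m_0$ be the integer attached to $p$ and $\e$ by Theorem~\ref{digits} in \S 5. Let $O\subset\cF(n,\chi)$ be an orbit of $\Gal(\bar\Q/\Qab)$ with $\#O\leq D$. Denote by $s(O)$ the least slope of a member of $O$, and by $O_0$ the set of members of $O$ with this slope.

Assume (a), and set $r=\#O_0\leq R$. For $1\leq m\leq m_0$, define
$$
t_m=\sum_{\substack{J\subset O\\ \#J=r}}\ \prod_{f\in J}a_p(f)^{Lm}.
$$
This is an algebraic integer in $\Qab$, and $H(t_m)\ll D^R$ by \eqref{weil}. The term with $J=O_0$ has smaller valuation than any other term, so $t_m\neq0$ and $v(t_m)=mrL\,s(O)$. Set $y=(p-1)rL\,s(O)$. By Lemma~\ref{L}, \eqref{weil} and Proposition~\ref{cyclo}, we have
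\begin{align}
y\in p^{-n}\Z,\qquad 0\leq y\ll1,\qquad W(my)\ll D^{2R}\quad(1\leq m\leq m_0).
\label{ycond}
\end{align}
By Theorem~\ref{digits}, there are $O(D^{2R/\kappa_p}p^{\e n})$ such numbers $y$. The pair $(y,r)$ determines $s(O)$, and by (a) at most $R$ orbits have a given value of $s(O)$. Hence there are $O(D^{2R/\kappa_p}p^{\e n})$ orbits of cardinality at most $D$. Multiplying by $D$, we obtain the first assertion.

Now assume (b). The operators $T_b$ on $S_k(Mp^n,\chi)$ with $b$ prime to $Mp$ span a $\Z[\chi]$-algebra, and each $\theta_f$ defines a homomorphism of this algebra into $\bar\F_p$. Thus distinct reductions of members of $\cF(n,\chi)$ are linearly independent. Each of them occurs fewer than $p$ times in $O_0$, so the function $\sum_{f\in O_0}\theta_f$ is not zero. It belongs to the $\F_p$-span of $\Theta$, which is a fixed finite set. Therefore we can find $b\ll1$, prime to $Mp$, such that
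$$
\sum_{f\in O_0}a_b(f)\not\equiv0\pmod\fm.
$$
This time we set
$$
t_m=\sum_{f\in O}a_b(f)\,a_p(f)^{Lm},\qquad 1\leq m\leq m_0.
$$
Again $t_m$ is an algebraic integer in $\Qab$, and $H(t_m)\ll D$ by \eqref{weil} and Deligne's bound for $a_b(f)$. For $f_0\in O_0$, Lemma~\ref{L} gives
$$
t_m/a_p(f_0)^{Lm}\equiv\sum_{f\in O_0}a_b(f)\pmod\fm,
$$
whence $v(t_m)=mL\,s(O)$. Thus $y=(p-1)L\,s(O)$ satisfies \eqref{ycond} with $D^2$ in place of $D^{2R}$. Counting the orbits as before, we obtain the second assertion.
\end{proof}

\smallskip
\noindent
{\bf Remark} : If $D$ is fixed, the case $m=1$ of \eqref{ycond} bounds the number of non-zero digits of $y$. Hence $E(n,\chi;D)$ is then bounded by a polynomial in $n$, that is, by a power of the logarithm of the level.

\subsection{The proof of Theorems~\ref{MAIN1} and \ref{MAIN2}}
Both theorems follow by combining Propositions~\ref{slopes} and \ref{count}. \qed

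\subsection{The proof of Corollary~\ref{COR}}
Twisting by a Dirichlet character permutes the set of all newforms of weight $k$ and commutes with $\Gal(\bar\Q/\Qab)$. Hence it does not change $d(f)$.

There are $\asymp p^{2n}$ newforms of weight $k$ on $\Gamma_1(Mp^n)$ for large $n$ (\cite{Martin}). For such a form $f$, let $p^c$ be the $p$-part of the conductor of its nebentypus. There are $O(p^{n/2})$ characters with $c\leq n/2$, and they account for $O(p^{3n/2})$ forms.

Suppose $c>n/2$. For a special or supercuspidal representation of $\GL(2,\Q_p)$, the conductor exponent is at least twice that of the central character (see \cite[Proposition 3.4]{Tunnell} for the supercuspidal case). Thus the component of $f$ at $p$ is a principal series, and its two characters have conductor exponents $c$ and $n-c$. Twisting $f$ by a suitable character modulo $p^{n-c}$ makes the second one unramified, and yields a member of $\cF(c,\chi)$ for some $\chi\in\cX_c$. Since $\#\cX_c\ll p^c$, the estimate \eqref{mainbound} shows that the number of $f$ with $d(f)\leq p^{\delta n}$ is
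$$
\ll p^{3n/2}+\sum_{n/2<c\leq n}p^{n-c}\,p^{c}\,p^{(A\delta+\e)n}\ll p^{3n/2}+n\,p^{(1+A\delta+\e)n}.
$$
It remains to choose $\e<1-A\delta$. \qed

\subsection{The proof of Theorem~\ref{MAIN3}}
Let $k=2$. Suppose that either $M=1$, or $M=2$ and $p\geq43$, and let $A$ be an exponent for which \eqref{mainbound} holds. Let $N=Mp^m$ with $m$ large, and set $n=\lfloor m/2\rfloor-1$. Choose an even primitive character $\chi$ modulo $p^n$. By the dimension formula (\cite{CO}), for both values of $M$ we have
$$
\#\cF(n,\chi)=\tfrac1{12}(p+1)p^{n-1}+O(1).
$$
Let $0<\e<1/A$. For $D=p^{(1/A-\e)n}$, the right-hand side of \eqref{mainbound} is $o(p^n)$. Hence there exists $f\in\cF(n,\chi)$ with $d(f)>p^{(1/A-\e)n}$.

Since $\chi$ is even, we can write $\chi=\psi^{-2}$, where $\psi$ has conductor $p^n$ if $p$ is odd and $2^{n+1}$ if $p=2$. Let $g$ be the newform attached to $f\otimes\psi$. It has trivial nebentypus, and $d(g)=d(f)$. The component of $f$ at $p$ is a principal series with one unramified character. Hence that of $g$ is a principal series whose characters restrict to $\psi$ and $\psi^{-1}$ on $\Z_p^\times$. In particular, the level of $g$ divides $Mp^{2n+2}$, and so it divides $N$.

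If $\sigma\in\Gal(\bar\Q/\Q)$ fixes $g$, then $g$ is also attached to $f^\sigma\otimes\psi^\sigma$, which forces $\psi^\sigma\in\{\psi,\psi^{-1}\}$. Thus $\Q(g)$ contains the maximal real subfield of $\Q(\psi)$, whose degree is $\gg p^n$. We conclude that
$$
\Delta(N)\geq[\Q(g):\Q]=d(g)\,[\Q(g)\cap\Qab:\Q]\gg p^{(1+1/A-\e)n}\gg N^{\frac12+\frac1{2A}-\e}.
$$
Since $\e$ can be taken arbitrarily small, this proves (1). We obtain (2) with $A=5$, and (3) from the fact that $1+2/\kappa_p\to3$ as $p\to\infty$. \qed

\section{Multiplicities of slopes}

In this section we prove Proposition~\ref{slopes}. When $p$ is odd, a weight is a continuous character $w$ of $\Z_p^\times$. The space of weights is a union of $p-1$ open unit discs with the coordinate $T(w)=w(\exp p)-1$. Forms of weight $k$ whose nebentypus has $p$-part $\psi$ lie over the weight $w_{k,\psi}(x)=x^{k-2}\psi(x)$. If $\psi$ has conductor $p^n$ with $n\geq2$, then
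\begin{align}
(p-1)\,v(T(w_{k,\psi}))=p^{2-n}.
\label{vT}
\end{align}

\subsection{The proof of Proposition~\ref{slopes} (1) and (2)}
Let $p$ be odd. By \cite[Theorem 1.2]{DY}, there exists $\rho<1$ such that the part of the eigencurve of tame level $M$ over the region $|T|>\rho$ has the following description.
\begin{itemize}
\item It is a disjoint union of spaces $Y_1,Y_2,\dots$, each finite and flat over this region.
\item There are rational numbers $\alpha_i\to\infty$ such that a point of $Y_i$ of weight $w$ has slope $\alpha_i\,v(T(w))$.
\item The sequence $(\alpha_i)$, with the degrees of the $Y_i$ as multiplicities, is a disjoint union of finitely many arithmetic progressions.
\end{itemize}
Let $R$ be the number of these progressions. Since $\alpha_i\to\infty$, none of them is constant, so any number occurs in the sequence with total multiplicity at most $R$. Therefore at most $R$ points over a given weight in the region have the same slope. The members of $\cF(n,\chi)$ define distinct points of the eigencurve over one weight, and by \eqref{vT} this weight lies in the region when $n$ is large. This proves (1).

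By the main theorem of \cite{BK}, if $\chi$ has conductor $2^n>4$ and $\chi(-1)=(-1)^k$, then the slopes of $U_2$ on the overconvergent forms of tame level $1$, weight $k$ and character $\chi$ are the numbers $2^{3-n}i$ $(i=0,1,2,\dots)$, each with multiplicity one. This proves (2). \qed

\subsection{}
From now on, let $p\geq43$ and $M=2$. Let $\mathbb D$ be the definite quaternion algebra over $\Q$ of discriminant $2$. We use automorphic forms on $\mathbb D^\times$ of maximal level away from $p$, normalized as in \cite{Buzzard04}. If $\psi$ is primitive modulo $p^n$ with $n\geq1$, the Jacquet--Langlands correspondence identifies the classical forms of weight $k$, level $p^n$ and character $\psi$ with the span of $\cF_k(2p^n,\psi)$. The identification respects $U_p$ and the operators $T_b$ with $b$ prime to $2p$.

\begin{lem}\label{weight3}
Let $\psi$ be an odd primitive character modulo $p^2$. Then fewer than $p$ members of $\cF_3(2p^2,\psi)$ have any given reduction $\theta$.
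\end{lem}
\begin{proof}
For a $p$-adic or mod $p$ representation $V$ of $K=\GL(2,\Z_p)$, let $S(V)$ be the Hecke module of $V$-valued forms on $\mathbb D^\times$ of maximal level. The class number of $\mathbb D$ is one, so $S(V)\cong V^\Gamma$, where $\Gamma$ is the unit group of a maximal order. Since $\#\Gamma=24$ is prime to $p$, the functor $S$ is exact. Our space of forms is $S(V)$ with $V=\Ind_{K_0(p^2)}^K(\psi)\otimes\Sym^1$, where $K_0(p^i)$ is the group of matrices which are upper triangular modulo $p^i$. Hence the number to be estimated is at most
\begin{align}
\sum_{\sigma}n_\sigma\dim\sigma^\Gamma,
\label{JH}
\end{align}
where $\sigma$ runs through the irreducible $\bar\F_p$-representations of $\GL(2,\F_p)$ such that $\theta$ occurs in $S(\sigma)$, and $n_\sigma$ is the multiplicity of $\sigma$ in the reduction of $V$. Recall that $\sigma=\Sym^{r-1}\otimes\det^c$ with $1\leq r\leq p$ and $c\in\Z/(p-1)\Z$, and that $r=\dim\sigma$.

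We first bound $n_\sigma$. Up to a twist, the reduction of $\Ind_{K_0(p^2)}^{K_0(p)}(\psi)$ is the space of functions on $\F_p$, on which the diagonal torus of $\GL(2,\F_p)$ acts by scaling the variable. The characters of the monomials $1,z,\dots,z^{p-1}$ are distinct, except that the first and the last agree. After tensoring with $\Sym^1$, each character $\xi$ of the torus thus occurs at most $3$ times. A given $\sigma$ is a constituent of $\Ind_{K_0(p)}^K(\xi)$ for two characters $\xi$ if $1<r<p$, and for one if $r\in\{1,p\}$, always with multiplicity one. Therefore $n_\sigma\leq6$, and $n_\sigma\leq3$ if $r\in\{1,p\}$.

The $22$ elements of $\Gamma$ other than $\pm1$ have determinant $1$ and order $3$, $4$ or $6$. The Brauer character of $\sigma$ takes on them the values $\sin(r\phi)/\sin\phi$ with $\phi\in\{\pi/3,\pi/2,2\pi/3\}$, which lie in $\{0,\pm1\}$. Hence $\dim\sigma^\Gamma\leq(r+11)/12$.

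It remains to list the possible $\sigma$. Let $\bar\rho$ be the semisimple mod $p$ Galois representation attached to $\theta$, and let $\omega$ and $\omega_2$ be the fundamental characters of levels $1$ and $2$. Suppose that $\theta$ occurs in $S(\Sym^{r-1}\otimes\det^c)$. Then its twist $b\mapsto b^{-c}\theta(b)$ occurs in $S(\Sym^{r-1})$. By exactness, this twist is the reduction of a newform of weight $r+1\leq p+1$ and level $2$ if $r>1$, and of the Eisenstein system of weight $2$ if $r=1$. By the theorems of Deligne and Fontaine (\cite[Theorems 2.5 and 2.6]{Edixhoven}), the semisimplification of $\bar\rho$ on the inertia group at $p$ is
$$
\omega^c\oplus\omega^{c+r}\qquad\text{or}\qquad \omega^c\otimes(\omega_2^{r}\oplus\omega_2^{pr}).
$$
The two shapes exclude each other. An ordering of the two characters determines $c$ and $r\bmod(p-1)$ in the first case, and it determines $c$ and $r$ in the second. Consequently, either \eqref{JH} has at most two terms, whose dimensions $r$ add up to at most $p+1$, or its terms are among three representations of dimensions $1$, $p$ and $p-2$. Accordingly, \eqref{JH} is at most
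$$
\frac{6(p+1+22)}{12}=\frac{p+23}2\qquad\text{or}\qquad\frac{3\cdot12+3(p+11)+6(p+9)}{12}=\frac{3p+41}4.
$$
Both numbers are less than $p$ for $p\geq43$.
\end{proof}

Let $I$ denote one of the sets $\{i\}$ and $(i,i+1)$ with $i=0,1,2,\dots$. For a weight $w$ with $|T(w)|>1/p$, let $V(I,w)$ be the sum of the generalized $U_p$-eigenspaces with slopes in $(p-1)v(T(w))\,I$, in the space of overconvergent forms on $\mathbb D^\times$ of weight $w$. By \cite[Theorem 1.3]{LWX}, the spectral curve of $U_p$ over the annuli $1/p<|T|<1$ is a disjoint union of spaces $X_I$, finite and flat over these annuli, such that the points of $X_I$ of weight $w$ have slopes in $(p-1)v(T(w))\,I$. In particular, $V(I,w)$ is finite dimensional. Let $\Lambda(I,w)$ be the multiset of the reductions modulo $\fm$ of the systems of eigenvalues of the $T_b$, $(b,2p)=1$, on $V(I,w)$.

\begin{lem}\label{constant}
For fixed $I$, the multiset $\Lambda(I,w)$ depends only on the annulus containing $w$.
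\end{lem}
\begin{proof}
Over any closed subannulus, the open and closed finite flat piece $X_I$ defines a finite projective module with a Hecke action, whose fibres are the spaces $V(I,w)$ (\cite[Theorem 3.3 and \S 5]{Buzzard07}). Let $h$ be a finite $\bar\Z_p$-linear combination of the $T_b$. Each coefficient of the characteristic polynomial of $h$ on $V(I,w)$ is then an analytic function $\sum_{j\in\Z}c_jT^j$ on the annulus. It is bounded by $1$, because the Hecke operators have norm at most $1$. Thus $|c_j|\rho^j\leq1$ for all $\rho$ in the open interval $(1/p,1)$, and so the inequality is strict when $j\neq0$. Every value of the function is therefore congruent to $c_0$ modulo $\fm$. This shows that the reduction of the characteristic polynomial of $h$ is independent of $w$. Given two weights in the annulus, we choose $h$ which separates the finitely many reductions occurring at either of them, and we see that the two multisets coincide.
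\end{proof}

\subsection{The proof of Proposition~\ref{slopes} (3)}
We use the classicality theorem: generalized $U_p$-eigenforms of weight $w_{l,\psi}$ and slope less than $l-1$ are classical (\cite[Proposition 4]{Buzzard04}). Note also that, for every $l\geq2$, each annulus of even weights contains a weight $w_{l,\psi}$ with $\psi$ primitive modulo $p^2$. By \eqref{vT}, the slopes on $V(I,w_{l,\psi})$ then lie in $I$ itself.

Let $n\geq2$, $\chi\in\cX_n$ and $w=w_{k,\chi}$. The members of $\cF(n,\chi)$ of a given slope lie in a single space $V(I,w)$. We claim that, after a twist by a character modulo $p$, the multiset $\Lambda(I,w)$ is contained in the multiset of reductions of $\cF_3(2p^2,\psi')$ for some primitive character $\psi'$ modulo $p^2$.

If $I\subset[0,2)$, we move $w$ to a weight $w_{3,\psi'}$ by Lemma~\ref{constant}, and the claim follows from classicality. Otherwise, $I=(i,i+1)$ or $I=\{i+1\}$ for some $i\geq1$. Set $l=i+3$, and move $w$ to a weight $w_{l,\psi}$ with $\psi$ primitive modulo $p^2$. The elements of $I$ are less than $l-1$, so $\Lambda(I,w)$ is the multiset of reductions of those $f\in\cF_l(2p^2,\psi)$ whose slopes lie in $I$. The complex conjugate $f^*$ of such a form belongs to $\cF_l(2p^2,\psi^{-1})$ and satisfies
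$$
a_p(f^*)=p^{l-1}/a_p(f),\qquad a_b(f^*)=\psi(b)^{-1}a_b(f)\quad\text{for }(b,2p)=1.
$$
Its slope lies in $I'=(l-1)-I$, which is $(1,2)$ or $\{1\}$. Hence the twist of $\Lambda(I,w)$ by $\psi^{-1}\bmod\fm$, which is a character modulo $p$, is contained in $\Lambda(I',w_{l,\psi^{-1}})$. Since $I'\subset[0,2)$, the claim follows from the first case.

The claim confines the reductions $\theta_f$ to a finite set independent of $n$ and $\chi$. Together with Lemma~\ref{weight3}, it proves (b). \qed

\section{Appendix: a bound for the number of certain digit patterns}

We prove the counting result used in Proposition~\ref{count}. Write $\kappa=\kappa_p$, and let $\log_p$ denote the real logarithm to the base $p$.

\begin{thm}\label{digits}
For any $\e>0$ there exists $m_0\in\N$, depending only on $p$ and $\e$, such that
$$
\#\{y\in p^{-n}\Z/\Z\mid W(my)\leq B\text{ for all }1\leq m\leq m_0\}\ll_{p,\e}B^{1/\kappa}\,p^{\e n}
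$$
for all $n\in\N$ and $B\geq1$.
\end{thm}

\subsection{The proof of Theorem~\ref{digits}}
Define a step function on $\R/\Z$ by $g(x)=\log_p(1+\lfloor p\{x\}\rfloor)$. It is non-negative, its integral is $\kappa$, and
\begin{align}
\log_pW(y)=\sum_{i=0}^{n-1}g(p^iy),\qquad y\in p^{-n}\Z/\Z.
\label{logW}
\end{align}

\begin{lem}\label{minor}
For any $\eta>0$, there exists a non-empty finite set $Z\subset\R/\Z$ with the following property. For any $\rho>0$, there exists $m_0\in\N$ such that
$$
\frac1{m_0}\sum_{m=1}^{m_0}g(mx)\geq\kappa-\eta
$$
for all $x\in\R/\Z$ at distance at least $\rho$ from $Z$.
\end{lem}
\begin{proof}
Approximating $g$ from below by a continuous function and using the Weierstrass theorem, we find a real trigonometric polynomial $h(x)=\sum_{|j|\leq Q}h_je^{2\pi ijx}$, with $Q\geq1$, such that $h\leq g$ everywhere and $h_0\geq\kappa-\eta/2$. Let $Z$ be the set of points of $\R/\Z$ of order at most $Q$. If $x$ is at distance at least $\rho$ from $Z$ and $1\leq|j|\leq Q$, then $jx$ is at distance at least $\rho$ from $0$, so that $|\sum_{m=1}^{m_0}e^{2\pi ijmx}|\leq(2\rho)^{-1}$. Hence
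$$
\frac1{m_0}\sum_{m=1}^{m_0}g(mx)\geq h_0-\frac1{2\rho m_0}\sum_{j\neq0}|h_j|,
$$
and it suffices to take $m_0$ large.
\end{proof}

Let $Z$ be the set attached to $\eta=\kappa\e/2$. Choose $\ell\in\N$ so large that
\begin{align}
3(\ell+1)\,\#Z\leq p^{\e\ell/2},
\label{ell}
\end{align}
and let $m_0$ be the integer attached to $\rho=p^{-\ell}$.

Let $y=\sum_{i=0}^{n-1}y_i\,p^{-i-1}$ be an element to be counted, and set $y_i=0$ for $i\geq n$. We call an index $0\leq i<n$ \emph{free} if $p^iy$ is at distance at least $p^{-\ell}$ from $Z$. Let $G\leq n$ be the number of free indices. Apply \eqref{logW} to $my$ and average over $1\leq m\leq m_0$. By Lemma~\ref{minor} and the non-negativity of $g$, we get $(\kappa-\eta)G\leq\log_pB$. Thus $\kappa G\leq\log_pB+\eta n$, that is,
\begin{align}
p^G\leq B^{1/\kappa}p^{\e n/2}.
\label{free}
\end{align}
If $i$ is not free, then $\{p^iy\}$ lies in one of at most $3\,\#Z$ intervals $[up^{-\ell},(u+1)p^{-\ell})$ with $u\in\Z$, which depend only on $Z$ and $\ell$. So the block $(y_i,\dots,y_{i+\ell-1})$ belongs to a fixed list of at most $3\,\#Z$ blocks.

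We now read the digits of $y$, starting from $i=0$. At a free index $i$ we record the single digit $y_i$ and pass to $i+1$. At any other index we record the block $(y_i,\dots,y_{i+\ell-1})$ and pass to $i+\ell$. We stop as soon as $i\geq n$. The element $y$ is determined by the following three data.
\begin{itemize}
\item[(i)] The starting positions of the blocks. Any $\ell$ consecutive indices contain at most one of them, so there are at most $(\ell+1)^{\lceil n/\ell\rceil}$ choices.
\item[(ii)] The contents of the blocks, for which there are at most $(3\,\#Z)^{\lceil n/\ell\rceil}$ choices.
\item[(iii)] The single digits. Their positions are determined by (i) and are all free, so by \eqref{free} there are at most $B^{1/\kappa}p^{\e n/2}$ choices.
\end{itemize}
By \eqref{ell}, the product of these three bounds is at most $p^{\e\ell/2}B^{1/\kappa}p^{\e n}$. This proves Theorem~\ref{digits}. \qed

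\end{document}
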